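\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\tg}{\tilde{\mathfrak{g}}}
\newcommand{\hg}{\hat{\mathfrak{g}}}
\newcommand{\ev}{{\bar0}}
\newcommand{\od}{{\bar1}}
\newcommand{\ptl}{\partial}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Vir}{Vir}
\DeclareMathOperator{\SVir}{SVir}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ad}{ad}
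\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1}\par\nobreak\smallskip\noindent}
\newcommand{\stat}[1]{\par\medskip\noindent{\bf #1.} }
\newcommand{\pf}[1][Proof]{\par\smallskip\noindent{\it #1.} }
\newcommand{\qed}{\hfill$\square$\par\smallskip}

\begin{document}
\begin{center}
{\large\bf Harish-Chandra Modules over Lie Superalgebras\\ Containing a Higher Rank Virasoro Algebra}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract:} We classify the Harish-Chandra modules over every lattice graded Lie superalgebra which contains a higher rank Virasoro algebra of the same rank and has uniformly bounded root spaces. Such a module is finite dimensional, or a submodule of a tensor module, or of highest weight type, and we determine exactly which modules of highest weight type occur. As an application, the Harish-Chandra modules over the higher rank superconformal algebras, with any number of supersymmetries, are described by finite irreducible conformal modules. The bound on the root spaces can be relaxed to polynomial growth, but not to exponential growth.}

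\sect{1. \ Introduction}
Patera and Zassenhaus \cite{PZ} generalized the Virasoro algebra by enlarging its index group. For a subgroup $M\cong\Z^n$ of $\C$, the {\it rank $n$ Virasoro algebra} $\Vir[M]$ has a basis consisting of $L_\mu$, $\mu\in M$, and a central element $c$, with
$$[L_\mu,L_\nu]=(\nu-\mu)L_{\mu+\nu}+\tfrac1{12}(\mu^3-\mu)\delta_{\mu,-\nu}\,c .$$
We write $\fv=\Vir[M]/\C c$. Adjoining odd elements indexed by $s+M$, where $2s\in M$, gives the super-Virasoro algebra $\SVir[M,s]$. One speaks of {\it higher rank} when $n\ge2$.

A {\it weight module} is a sum of eigenspaces $V_\lambda$ of $L_0$. It is {\it quasi-finite} if these are finite dimensional, {\it uniformly bounded} if their dimensions have a common bound, and a {\it Harish-Chandra module} if it is quasi-finite and irreducible. The basic examples are the modules $A_{a,b}$ of the intermediate series, with basis $\{x_\nu\,|\,\nu\in M\}$ and action $L_\mu x_\nu=(a+\nu+b\mu)x_{\mu+\nu}$.

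Mathieu \cite{Ma} classified the Harish-Chandra modules for $n=1$. For $n\ge2$, Su \cite{Su1,Su2} proved that a Harish-Chandra module over $\Vir[M]$ or $\SVir[M,s]$ is of the intermediate series or finitely-dense, and Lu and Zhao \cite{LZ} identified the remaining $\Vir[M]$-modules with those built by Billig and Zhao \cite{BZ}. Larger algebras containing $\fv$ have since been treated one family at a time, notably the Witt algebras \cite{MZ,BF1} and the Witt superalgebras \cite{XL,BFIK}. For Virasoro and Witt algebras, arbitrary index groups are allowed in \cite{GLZ,LX}. The superconformal algebras of rank $n=1$ are studied in \cite{CL,MMZ}. All these works use the explicit bracket of the algebra in hand, yet their answers look alike. This suggests a question:

{\it Does the presence of a higher rank Virasoro subalgebra alone determine the form of the Harish-Chandra modules?}

We show that it does. Let $\G\subset\C$ be a group containing $M$ with finite index. Call a Lie superalgebra $\fg$ {\it of Virasoro type of rank $n$} if $\fg_\ev$ contains $\fv$, or contains $\Vir[M]$ with $c$ central in $\fg$, and
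$$\fg=\bigoplus_{\gamma\in\G}\fg_\gamma,\qquad \fg_\gamma=\{x\,|\,[L_0,x]=\gamma x\},\qquad \sup_\gamma\dim\fg_\gamma<\infty.\eqno(1.1)$$
Nothing else is assumed about the bracket. Examples are $\SVir[M,s]$, the Witt algebras and superalgebras, and the full toroidal algebras. For $n\ge2$ the element $c$ kills every Harish-Chandra module (Lemma 2.1 and Schur's lemma), so we assume $\fv\subset\fg$. Modules are $\Z_2$-graded and taken up to parity change.

We need two constructions. Let $\DD=\Hom(\G,\C)=\C\ptl\oplus\DD'$, where $\ptl$ is the inclusion of $\G$ in $\C$. Let $d\in\DD$ act on $\fg_\gamma$ by $d(\gamma)$, put $\tg=\fg\rtimes\DD'$, and identify $\ptl$ with $L_0$. Write $L_\mu=t^\mu\ptl$, so that $\fv=A\ptl$ with $A=\C[M]$. Let $\fm\subset A$ be the ideal generated by all $t^\mu-1$, and set $\fv(N)=\fm^N\ptl$. An {\it isotropy subalgebra} is a subalgebra $\fl\subset\tg$ which contains $\fv(1)$, contains $[\fv(N),\fg]$ for large $N$, and satisfies
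$$\tg_\ev=\DD\oplus\fl_\ev,\qquad \fl_\od=\{x\in\fg_\od\,|\,[x,\fg_\od]\subset\fl_\ev\}.\eqno(1.2)$$
It has finite codimension (Lemma 2.3). A {\it fiber} is a finite dimensional irreducible $\fl$-module $F$ killed by $[\fv(N),\fg]$ for large $N$. For $\alpha\in\DD^*$, the {\it tensor module} $\TT(\fl,F,\alpha)$ is the sum of the $\DD$-weight spaces of $\Hom_{U(\fl)}(U(\tg),F)$ with weights in $\alpha+\G$. By the PBW theorem each has dimension $2^q\dim F$, where $q=\dim\fg_\od/\fl_\od$. For $\fg=\fv$ and $\G=M$ these are the modules $A_{a,b}$.

Next, a surjective homomorphism $f:\G\to\Z$ defines a grading $\fg^k=\bigoplus_{f(\gamma)=k}\fg_\gamma$, and $\fg^0$ is of Virasoro type of rank $n-1$. Given an irreducible weight $\fg^0$-module $X$, let $\fg^k$ kill it for $k>0$, induce to $\fg$, and denote the unique irreducible quotient by $V_f(X)$.

\stat{Theorem 1.1}{\it Let $\fg$ be of Virasoro type of rank $n\ge2$. Its Harish-Chandra modules are exactly:

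(1) the finite dimensional irreducible modules killed by $\fv$;

(2) the irreducible submodules of the tensor modules over $\fg$;

(3) the modules $V_f(X)$, where $X$ is an irreducible submodule of a tensor module $\TT(\fl,F,\alpha)$ over $\fg^0$ such that
$$\mbox{the bracket }\ \fg^k\times\fg^{-k}\to\tg^0/\Ann_\fl F\ \mbox{ has finite rank for every }k>0.\eqno(1.3)$$
Moreover, $\fg$ and each $\fg^0$ have only finitely many isotropy subalgebras $\fl$, and all fibers of a given $\fl$ factor through one finite dimensional quotient of $\fl$.}

\medskip
Finite rank means that the left kernel, or equivalently the right kernel, has finite codimension. Condition (1.3) is not automatic (Remark 3.2).

For the application, let $R$ be a Lie conformal superalgebra \cite{CK} with translation operator $T$. Assume that $R$ is free of finite rank over $\C[T]$, that $R=[R,R]$, and that some even $\omega\ne0$ satisfies $[\omega_\lambda\omega]=(T+2\lambda)\omega$ and $\omega_{(0)}=T$ on $R$. Fix a grading of $R$ by $\G/M$ in which $\omega$ has degree $0$. The {\it higher rank superconformal algebra} $\fg(R)$ is spanned by symbols $a_\gamma$, for $\gamma\in\G$, linear in $a\in R_{\gamma+M}$, with
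$$(Ta)_\gamma=-\gamma a_\gamma,\qquad[a_\gamma,b_\delta]=\sum_{j\ge0}\frac{\gamma^j}{j!}(a_{(j)}b)_{\gamma+\delta}.\eqno(1.4)$$
It is of Virasoro type, with $L_\mu=-\omega_\mu$. Call a conformal module $\NN$ {\it normalized} if it is finite, irreducible and nontrivial, and $\omega_{(0)}=T$ on it. The formulas (1.4) define a $\fg(R)$-module $\NN[\alpha]$ spanned by $w_\lambda$, for $w\in\NN$ and $\lambda\in\alpha+\G\subset\C$. Note that $\fg(R)^0=\fg(R^f)$, where $R^f=\sum_{f(\gamma)=0}R_{\gamma+M}$ and the index group is $\ker f$.

\stat{Theorem 1.2}{\it Let $n\ge2$. The nontrivial Harish-Chandra modules over $\fg(R)$ are exactly the nontrivial irreducible quotients of the modules $\NN[\alpha]$ with $\NN$ normalized, and the modules $V_f(X)$ with $X$ such a quotient for $\fg(R^f)$. If $\G=M$, then $\NN[\alpha]$ has a unique irreducible quotient, and the two families are parametrized bijectively by the pairs $(\NN,\alpha+M)$ and the triples $(f,\NN,\alpha+\ker f)$.}

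\medskip
The centerless algebras of \cite{Su2} are the cases $R=K_0$ and $R=K_1$. The theorem applies equally to $K_N$ $(N\ne4)$, $K_4'$, $W_N$, $S_{N,0}$ and $CK_6$, whose finite irreducible modules are listed in \cite{CK,BKL1,BC,BKLR,BKL2}. Finally we ask whether the bound in (1.1) is needed.

\stat{Theorem 1.3}{\it Let $n\ge2$, and require in (1.1) only that each $\fg_\gamma$ be finite dimensional.

(1) If $\dim\fg_\gamma$ grows at most polynomially on $\G\cong\Z^n$, then it is bounded. Whatever the growth, $\fg$ acts on each uniformly bounded Harish-Chandra module through a quotient with uniformly bounded root spaces.

(2) For every $M$ there is a simple Lie algebra $\fg\supset\fv$, with $\dim\fg_\gamma$ growing at most exponentially, whose adjoint module is neither uniformly bounded nor of the form $V_f(X)$.}

\medskip
We leave open the case of intermediate growth, and we do not treat index groups that are not finitely generated. Rank one analogues of the first assertion of (1) and of the algebra in (2) appear in \cite{CLY}.

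Our inputs are the classification for $\Vir[M]$ itself and the differentiators of Billig and Futorny \cite{BF1,BF2}. From these we construct $\fl$ as an algebra of locally finite operators on a space of functionals. Lemmas 2.5 and 2.6 are dual forms of locality, proved in rank one by Billig \cite{Bi}, and of Dong's lemma. The use of finitely generated $S(\DD)$-modules follows the theory of pseudoalgebras \cite{BDK}.

Section 2 collects the preliminaries and settles the uniformly bounded case. Section 3 completes the proofs of the three theorems.

\sect{2. \ Preliminaries and the Uniformly Bounded Case}
In this section $n\ge1$. A weight $\fv$-module is called {\it bounded} if it is uniformly bounded and its weights lie in finitely many cosets of $M$. Part (1) of the next lemma is from \cite{Ma,Su1,BF2}, and it implies that bounded modules have finite length. Part (2) is from \cite{LZ,BZ}; see also \cite[\S2]{GLZ}.

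\stat{Lemma 2.1}{\it (1) A nontrivial irreducible bounded $\fv$-module is a quotient of some $A_{a,b}$ with $b\ne1$, and all nonzero elements of $a+M$ are weights of it.

(2) Let $n\ge2$ and let $S$ be a Harish-Chandra $\Vir[M]$-module. Then $cS=0$. If $S$ is not uniformly bounded, there are $\lambda\in\C$ and a surjective $f:M\to\Z$, called the type of $S$, such that the set of weights is $\{\lambda+\mu\,|\,f(\mu)\le0\}$, possibly with $0$ removed, and the multiplicities are bounded on each level set of $f$.}

\stat{Lemma 2.2}{\it For a bounded module $X$ there is $m$ such that, for every $\mu\in M$, the function $\nu\mapsto L_{\mu-\nu}L_\nu|_X$ is a polynomial of degree $<m$ on $M\cong\Z^n$.}
\pf By \cite[Proposition 4.6]{BF2}, $L_{\mu-jh}L_{jh}|_X$ is a polynomial in $j\in\Z$ of degree bounded independently of $\mu,h\in M$. Let $h\neq0$ and put $Q(j)=L_{\mu-jh}L_{\nu+jh}|_X$. The identity
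$$[L_\nu,L_{\mu-jh}L_{jh}]=(\mu-jh-\nu)L_{\mu+\nu-jh}L_{jh}+(jh-\nu)Q(j)$$
shows that $(jh-\nu)Q(j)$ is a polynomial of bounded degree. Replacing $(\mu,\nu,j)$ by $(\mu-h,\nu+h,j-1)$ shows the same for $(jh-\nu-2h)Q(j)$, hence for $Q(j)$. Now let $h$ run through a basis of $M$.\qed

Equivalently, the map $p\otimes q\mapsto(p\ptl)(q\ptl)|_X$ vanishes on the $m$th power of the kernel of the multiplication $A\otimes A\to A$. A {\it box} is a translate of $\{0,\dots,m-1\}^n$ in $M$. By interpolation, for every box $B$,
$$L_\mu L_0\in{\rm span}\{L_{\mu-\nu}L_\nu\,|\,\nu\in B\}\quad\mbox{on }X.\eqno(2.1)$$
Also, as in \cite{LX}, the identity $[t^{-\mu}p\ptl,t^\mu q\ptl]-[p\ptl,q\ptl]=2\mu pq\ptl$ gives
$$\fv(i+j)\subset[\fv(i),\fv(j)]\subset\fv(i+j-1).\eqno(2.2)$$

\stat{Lemma 2.3}{\it Let $X$ be bounded and $B$ a box. (1) If $\lambda\ne0$, then $X_\lambda=\sum_{\nu\in B}L_\nu X_{\lambda-\nu}$, and no nonzero vector of $X_\lambda$ is killed by all $L_\nu$, $\nu\in B$. (2) Each $\fv(N)X$ has finite codimension in $X$.}
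\pf Part (1) is (2.1) with $\mu=0$, for the boxes $-B$ and $B$. For (2), fix a translate of a box in each coset containing weights. Let $E$ be the sum of $X_0$ and the weight spaces indexed by these translates. Applying (2.1) to vectors of nonzero weight gives $\fv X=\fv E$. Since $X=X_0+\fv X$ and $\dim\fv/\fv(N)<\infty$, the claim follows.\qed

Let $H=S(\DD)$, filtered by degree. We let $\DD$ act on weight modules by scalars on the weight spaces, compatibly with its action on the algebra and with $\ptl=L_0$. For bounded $X$, consider the following part of the full dual:
$$X^\sharp=\{\vp\in X^*\,|\,\fv(N)\vp=0\mbox{ for some }N\}.$$
It is stable under $\fv$ and $\DD$. By Lemma 2.3(2), it is a union of finite dimensional $\fv(1)$-modules. Put $\ell_\mu=L_\mu-L_0$, fix $h\in M\setminus\{0\}$, and set $e=\ell_h/h\in\fv(1)$.

\stat{Lemma 2.4}{\it The $H$-module $X^\sharp$ is finitely generated, and its torsion elements vanish on $X_\lambda$ for $\lambda\ne0$. The real parts of the eigenvalues of $e$ on $X^\sharp$ are bounded above.}
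\pf Let $\vp\in A_{a,b}^\sharp$ with $b\ne1$. For each $\nu$, the expression
$$\vp(L_{\mu-\nu}x_\nu)=(a+b\mu+(1-b)\nu)\vp(x_\mu)$$
is polynomial in $\mu$. Comparing two values of $\nu$, we see that $\vp(x_\mu)$ is polynomial. So $S^\sharp$ embeds in $H$ if $S$ is irreducible and nontrivial, while $\ptl S^\sharp=0$ if $S$ is trivial. Induction on the length, with the exact sequence $0\to(X/S)^\sharp\to X^\sharp\to S^\sharp$, shows that $X^\sharp$ is finitely generated and that a power of $\ptl$ kills its torsion.

Write $X^\sharp=HE$ with $E$ finite dimensional and $e$-stable. Since $[e,d]=-d(h)(e+\ptl/h)$ for $d\in\DD$, the filtration $H_{\le k}E$ is $e$-stable, and every eigenvalue of $e$ is an eigenvalue on $E$ minus a nonnegative integer.\qed

\stat{Lemma 2.5}{\it Let $X',X''$ be bounded, $\beta$ a $\fv(N)$-invariant bilinear form on $X'\times X''$, and $z\in\fv$. Then the form $z\beta$ vanishes on $X'\times\fv(K)X''$ for large $K$.}
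\pf Let $D'_p,D''_p$ be the actions of $p\ptl$ on forms through the first and the second argument. Choose $m\ge1$ as in Lemma 2.2 for both modules. On $A^{\otimes3}$ define
$$\Phi(p\otimes q\otimes r)=D'_pD''_q(D'_r+D''_r)\beta=D''_q(D'_pD'_r)\beta+D'_p(D''_qD''_r)\beta.$$
For $i=1,2$ let $I_i$ be the kernel of the multiplication of the $i$th factor with the third. The two terms on the right vanish on $I_1^m$ and $I_2^m$ respectively. Also $\Phi$ vanishes on $J=A\otimes A\otimes\fm^N$. So it vanishes on the ideal $(I_1^m+J)(I_2^m+J)$, which contains $\fm^{N+m}\otimes\fm^{N+m}\otimes A$. As $z\beta$ is $\fv(N+1)$-invariant, for $p,q\in\fm^{N+m}$ we get
$$D''_qD''_p(z\beta)=-D''_qD'_p(z\beta)=0.$$
By (2.2) we may take $K=2(N+m)$.\qed

To avoid repeating the argument in Section 3, we work through Lemma 2.9 in the following setting. The algebra $\fg$ is of Virasoro type, and $f:\G\to\Z$ is either zero, or surjective with $n\ge2$. The module $V$ is irreducible, $V\ne V_0$, and for some weight $\lambda_0$ the spaces $V^j=\bigoplus_{f(\gamma)=j}V_{\lambda_0+\gamma}$ satisfy
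$$V=\bigoplus_{j\le0}V^j,\qquad\mbox{each $V^j$ is uniformly bounded}.\eqno(2.3)$$
By the PBW theorem $V^0$ is an irreducible $\fg^0$-module. The uniformly bounded case is $f=0$. {\it In this setting $M,A,\fv,\DD,H$ denote the objects attached to $\fg^0$.} We extend a basis of $\DD'$ to homomorphisms on $\G$, so that $\DD$ acts on $\fg$ and $V$. All $\fg^i$ and $V^j$ are bounded $\fv$-modules. Define
$$V^\natural=\Big\{\vp\in\bigoplus_j(V^j)^*\ \Big|\ \mbox{for each $i$ some $\fv(N)$ kills $\vp$ and $\fg^i\vp$}\Big\}.$$
For $\vp\in V^\natural$ we have $[\fv(N),\fg^i]\vp=0$ for large $N$, and $\dim\fg^i\vp<\infty$ by Lemma 2.3(2).

\stat{Lemma 2.6}{\it The space $V^\natural$ is stable under $\fg$ and $\DD$. Its part $V^\natural\cap(V^0)^*$ is a nonzero, finitely generated, torsion-free $H$-module.}
\pf Stability under $\DD$ follows from $[\DD,\fv(N+1)]\subset\fv(N)$. Let $\vp\in V^\natural$ and $y\in\fg^j$, and let $\fv(N)$ kill $\vp$, $\fg^i\vp$, $\fg^j\vp$ and $\fg^{i+j}\vp$. For $z\in\fv(N)$ and $x\in\fg^i$,
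$$zxy\vp=[z,x]y\vp=[[z,x],y]\vp\in\fg^{i+j}\vp .$$
So products of two elements of $\fv(N)$ kill $\fg^iy\vp$, and $y\vp\in V^\natural$ by (2.2).

Choose $\lambda\ne0$ and $0\ne w\in V_\lambda^*$. Put $\psi(v)=w(L_{\lambda-\lambda'}v)$ for $v\in V_{\lambda'}$ with $\lambda'\in\lambda+M$, and let $\psi$ vanish on the other weight spaces. By Lemma 2.2, $\fv(m)\psi=0$. Lemma 2.5, applied to the forms $\psi(xv)$ with $x\in\fg^i$, gives $\ptl\psi\in V^\natural$. This functional equals $-\lambda^2w$ on $V_\lambda$, so it is nonzero. Since $V^0$ generates $V$, it follows that $V^\natural\cap(V^0)^*\ne0$.

Finite generation follows from Lemma 2.4. A nonzero torsion element would be supported on $V_0$. By irreducibility, a suitable element of $U(\fg)$ would carry it to a nonzero element of $V^\natural$ supported on $V_\lambda$. Such an element is torsion, contrary to Lemma 2.4.\qed

The next lemma adapts a theorem of Fernando and Kac on finite dimensional Lie algebras (see \cite{Fe}). Let $\fa$ be a Lie algebra and $Y$ an $\fa$-module with $\dim\fa\vp<\infty$ for all $\vp\in Y$. Let $\bar\fa$ be the Lie algebra of those operators on $Y$ which agree on each finite dimensional subspace with an element of $\fa$. The annihilators of these subspaces define a linearly compact topology on $\bar\fa$.

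\stat{Lemma 2.7}{\it The locally finite operators in $\bar\fa$ form a closed subalgebra $\ff$, and $\dim U(\ff)\vp<\infty$ for all $\vp\in Y$.}
\pf Let $\ff'$ be the closed span of $\ff$, and let $x,y\in\ff$. For every finite dimensional $x$-stable subspace $E$, the finite dimensional space $\bar\fa|_E$ is stable under $\ad x$. Hence $\exp(sx)\,y\exp(-sx)$ lies in $\bar\fa$, and so in $\ff$, for all $s\in\C$. Differentiating on each $E$ gives $[x,y]\in\ff'$. Thus $\ff'$ is a subalgebra. Choose $x_1,\dots,x_r\in\ff$ forming a basis of $\ff'$ modulo the annihilator of $\vp$. Then $U(\ff')\vp=\C[x_1]\cdots\C[x_r]\vp$ is finite dimensional, and $\ff'=\ff$.\qed

Now take $\fa=\tg^0_\ev$. Let $Y$ have minimal $H$-rank among the nonzero $\fa$-submodules of $V^\natural\cap(V^0)^*$ of a single parity. The following lemma is the main step of the classification.

\stat{Lemma 2.8}{\it $\bar\fa=\DD\oplus\ff$.}
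\pf We have $\DD\cap\ff=0$ because $Y$ is torsion-free. Let $Z$ be the continuous dual of $\bar\fa$, so that $\bar\fa=Z^*$. It embeds in $\fa^\sharp$, so Lemma 2.4 applies to it. The action on $Y$ defines an $\bar\fa$-homomorphism
$$\kappa:Y\to Z\otimes Y,\qquad x\vp=\langle x,\kappa(\vp)\rangle .$$

{\bf Claim.} If $a\in\bar\fa$ commutes with $\DD$, then $a\in\DD+\ff$.

Let $Z'$ be $Z$ modulo torsion. The induced map $Y\to Z'\otimes Y$ is nonzero, since otherwise all $L_\mu$ with $\mu\ne0$, and hence $\ptl$, would kill $Y$. Write $H\otimes H=\C[u,u']$, using a basis of $\DD$ in each factor. As $a$ is $H$-linear, it satisfies on $Y$ a monic equation $P(u;a)=0$ over $H$. Therefore $P(u+u';a\otimes1+1\otimes a)$ has nonzero kernel on the finitely generated torsion-free $\C[u,u']$-module $Z'\otimes Y$. Over the algebraic closure of $\C(u,u')$ we obtain eigenvalues $\eta(u)$ of $a$ on $Z'$ and $\theta(u')$ of $a$ on $Y$ with
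$$P(u+u';\eta(u)+\theta(u'))=0 .$$
So $\eta+\theta$ is algebraic over $\C(u+u')$, and is killed by each $\ptl/\ptl u_i-\ptl/\ptl u'_i$. Hence $\ptl\theta/\ptl u_i'=\ptl\eta/\ptl u_i$. This element is algebraic over both $\C(u)$ and $\C(u')$, so it is a constant. Thus $\theta$ is affine, and $a-d$ has an eigenvector in $Y$ for some $d\in\DD$.

If $E$ is finite dimensional and stable under $a-d$, so is $E+\fa E$. The vectors on which $a-d$ is locally finite therefore form a nonzero submodule, which has the same rank as $Y$. It is finitely generated over $H$, so a nonzero polynomial in $a-d$ kills it. That polynomial also kills the torsion-free module $Y$. The claim is proved.

Suppose that the closed subspace $\DD+\ff$ is proper. The image of $\fv(1)$ lies in $\ff$, and $[\fv(1),\DD]\subset\C\ptl+\fv(1)$. So the annihilator of $\DD+\ff$ in $Z$ is a nonzero $\fv(1)$-module. By (2.2) and the congruence $[\ell_\mu,\ell_\nu]\equiv\nu\ell_\mu-\mu\ell_\nu$ modulo $\fv(2)$, each $\fv(1)/\fv(N)$ is solvable, and its characters have the form $\ell_\mu\mapsto b\mu$. Lie's theorem gives $b\in\C$ and $0\ne\xi\in Z$ with
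$$\xi(\DD+\ff)=0,\qquad\xi([\ell_\mu,x])=b\mu\,\xi(x)\quad(\mu\in M,\ x\in\bar\fa).\eqno(2.4)$$

{\it Case 1:} $b=1$. Then $e\xi=-\xi$. Choose $x\in Z^*$ with $\xi(x)\ne0$ which vanishes on the generalized eigenspaces of $e$ for eigenvalues other than $-1$. Since $\kappa$ commutes with $e$, the operator $x$ raises generalized $e$-eigenvalues on $Y$ by $1$. By Lemma 2.4 it is locally nilpotent. So $x\in\ff$, contrary to (2.4).

{\it Case 2:} $\xi$ is torsion. By Lemma 2.4, $\xi$ is nonzero on an element of $\fa$ of weight $0$. This element commutes with $\DD$, so the claim contradicts (2.4).

{\it Case 3:} $b\ne1$ and $\xi$ is not torsion. Choose an $H$-linear map $\pi:Z\to H$ with $\pi(\xi)\ne0$. As $M$ is Zariski dense in $\DD^*$, there is $\nu\in M\setminus\{0\}$ with $\pi(\xi)(-\nu)\ne0$. The functional $\zeta\mapsto\pi(\zeta)(-\nu)$ is an element $x\in\bar\fa$ with $[d,x]=d(\nu)x$ for $d\in\DD$. Then $a=[L_{-\nu},x]$ commutes with $\DD$, while $\xi(a)=(1-b)\nu\,\xi(x)\ne0$. Again the claim contradicts (2.4).\qed

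\stat{Lemma 2.9}{\it $V^0$ embeds in a tensor module over $\fg^0$ satisfying (1.3).}
\pf Let $\fl_\ev$ be the preimage of $\ff$ in $\fa$, and define $\fl_\od$ by (1.2). Choose a nonzero finite dimensional $\ff$-submodule $E_0\subset Y$. Its stabilizer in $\fa$ is exactly $\fl_\ev$, by Lemma 2.8 and torsion-freeness. Hence every element of $\fg^0$ which kills $E_0+\fg^0E_0$ lies in $\fl$. In particular $\fl$ contains $[\fv(N),\fg^0]$ for large $N$, and is an isotropy subalgebra.

The stabilizer of $E_0$ in $\fl$ has finite, purely odd codimension, so $U(\fl)E_0$ is finite dimensional. Let $E$ be an irreducible submodule of it. Then $F=E^*$ is a fiber. Evaluation is a nonzero $\fl$-map $V^0\to F$, so Frobenius reciprocity embeds $V^0$ in some $\TT(\fl,F,\alpha)$.

Put $E'=E+E_0+\fg^0E_0$ and let $k>0$. By (2.3), $\fg^{-k}E'=0$. The elements $y\in\fg^k$ with $yE'=0$ form a subspace of finite codimension. For these $y$, the space $[y,\fg^{-k}]$ kills $E'$, so it lies in $\Ann_\fl F$. This is (1.3).\qed

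\stat{Lemma 2.10}{\it A Lie superalgebra $\fg$ of Virasoro type has finitely many isotropy subalgebras $\fl$. Each has an ideal of finite codimension which kills all its fibers.}
\pf Let $Z_\fl$ be the sum of the finite dimensional $\fl$-stable subspaces $E$ of $\tg^\sharp$. For such $E$, the space $E+\tg E$ is finite dimensional and $\fl$-stable. For large $N$ it is mapped into $E$ by $\fv(N)$, hence killed by $\fv(2N)$. So $Z_\fl$ is a $\tg$-module. It contains $\fl^\perp$, and $L_\mu\notin\fl$ for all $\mu$, so it has positive $H$-rank by Lemma 2.4.

If $\fl\ne\fl'$, then $\fl_\ev+\fl'_\ev$ contains a nonzero $d\in\DD$. By Lemma 2.7, $d$ is locally finite on every common subquotient of $Z_\fl$ and $Z_{\fl'}$, so such a subquotient is torsion. The rank of a sum of modules $Z_\fl$ for distinct $\fl$ is therefore the sum of their ranks. Thus the number of isotropy subalgebras is at most the rank of $\tg^\sharp$.

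Write $Z_\fl=HE$ with $E$ as above. The $\fl_\ev$-module $H_{\le k}E/H_{\le k-1}E$ is a quotient of $S^k(\tg_\ev/\fl_\ev)\otimes E$. So the ideal $\fk$ of $\fl_\ev$ annihilating $E$ and $\tg_\ev/\fl_\ev$ acts locally nilpotently on $Z_\fl$. For large $N$ we have $\fv(N)\subset\fk$, so $[\fk,\fl_\ev]$ contains $[\fv(2N),\fg_\ev]$ and has finite codimension. For any fiber $F$ we have $(\Ann_\fl F)^\perp\subset Z_\fl$. Hence the image of $\fk$ in $\End F$ is a nilpotent Lie algebra, and $[\fk,\fl_\ev]$ kills all $\fl_\ev$-composition factors of $F$.

The common annihilator of these factors, over all fibers, thus has finite codimension. It is therefore determined by finitely many fibers $F_1,\dots,F_r$. The even part of the ideal $\bigcap_i\Ann_\fl F_i$ acts nilpotently on every fiber. By Engel's theorem and irreducibility, this ideal kills every fiber.\qed

\pf[Proof of Theorem 1.1 for uniformly bounded modules] The modules in (1) and (2) are clearly uniformly bounded. Let $V$ be a uniformly bounded Harish-Chandra module. If $V=V_0$, it is as in (1). Otherwise Lemma 2.9 with $f=0$ shows that it is as in (2). The last assertion of the theorem is Lemma 2.10.\qed

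\sect{3. \ Proofs of the Theorems in the General Case}
We return to the notation of Section 1, with $n\ge2$, and fix a Euclidean norm $|\cdot|$ on $\G\otimes\mathbb R$. A quasi-finite $\fv$-module $V$ has local composition series: given finitely many weights, there is a finite filtration each of whose factors is irreducible or has none of these weights. Thus $\dim V_\lambda=\sum_S[V:S]\dim S_\lambda$, the sum being over the irreducible subquotients. The dimension count in the next lemma follows \cite{Su1,MZ}.

\stat{Lemma 3.1}{\it Let $V$ be a quasi-finite $\fg$-module with weights in one coset of $\G$ which is not uniformly bounded. Then $V$ has an irreducible $\fv$-subquotient $S$ of some type $f$. For every $u\in M$ with $f(u)>0$ and every large $\rho$, there are $k>0$ and a nonzero vector $v\in V$ of nonzero weight such that}
$$\fg_\gamma v=0\quad\mbox{\it whenever }\ |\gamma-jku|\le(j+2)\rho\ \mbox{\it for some integer }j\ge1.\eqno(3.1)$$
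\pf If all irreducible subquotients were bounded, then by Lemma 2.1 the multiplicity would be constant on the nonzero elements of each coset of $M$. So $S$ exists. Take $\lambda$ as in Lemma 2.1(2). The module $\bigoplus_kS_{\lambda-ku}$ over ${\rm span}\{L_{ju}\}$ has nonzero weights but is supported on a half-line. By Lemma 2.1(1) its multiplicities are unbounded.

Let $\rho$ be so large that every ball of radius $\rho$ contains a box for the bounded module $\fg$. Choose $k$ with $k|u|>3\rho$, $\lambda\ne ku$ and
$$\dim V_{\lambda-ku}>\sup_\gamma\dim\fg_\gamma\cdot\sum_{\delta\in\G,\ |\delta|\le3\rho}\dim V_{\lambda+\delta}.$$
Then some $0\ne v\in V_{\lambda-ku}$ satisfies (3.1) for $j=1$. Let $j\ge2$ and $\gamma=jku+\delta$ with $|\delta|\le(j+2)\rho$. Note that $\gamma\ne0$. Take a box $B$ within distance $\rho$ of $ku+2\delta/(j+2)$. For $\nu\in B$ we have $|\nu-ku|\le3\rho$ and $|\gamma-\nu-(j-1)ku|\le(j+1)\rho$. Since $\fg_\gamma=\sum_{\nu\in B}[L_\nu,\fg_{\gamma-\nu}]$ by Lemma 2.3, (3.1) follows by induction.\qed

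\pf[Proof of Theorem 1.1] Let $V$ be a Harish-Chandra module which is not uniformly bounded, and take $f,u$ as in Lemma 3.1. The vectors $v$ such that, for each $\gamma$, one has $\fg_{\gamma+ju}v=0$ for $j\gg0$ form a submodule. By (3.1) it is nonzero, hence equal to $V$.

Let $S'$ be a nontrivial irreducible $\fv$-subquotient of $V$, and take a nonzero vector of nonzero weight in it. This vector is killed by $L_{ju}$ for $j\gg0$. By Lemma 2.3(1) for ${\rm span}\{L_{ju}\}$, the module $S'$ is not bounded, and its type $f'$ satisfies $f'(u)\ne0$. If $f'(u)<0$, the vector is also killed by $L_{-ju}$ for $j\gg0$, hence by $L_0$, which is absurd. So $f'(u)>0$ whenever $f(u)>0$, and therefore $f'=f$.

Extend $f$ to $\G$ and rescale it so that $f(\G)=\Z$. It divides the weights into levels. Fix a coset of $M$ and a nonzero $\lambda$ in it. Every nontrivial subquotient $S'$ with a weight in this coset at or above the level of $\lambda$ has $\lambda$ as a weight. So there are at most $\dim V_\lambda$ of them, counted with multiplicity. By Lemma 2.1(2), the levels of $V$ are bounded above and each is uniformly bounded. Thus (2.3) holds and $V=V_f(V^0)$. By Lemma 2.9, $V$ is as in (3).

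Conversely, let $V=V_f(X)$ be as in (3). For a graded $\fg$-module $W$, let $W^\flat$ consist of those $\vp\in\bigoplus_j(W^j)^*$ with $\dim\fg^i\vp<\infty$ for all $i$. It is a submodule, because $\fg^iy\vp\subset y\fg^i\vp+\fg^{i+j}\vp$ for homogeneous $y\in\fg^j$.

The subalgebra $\fk=\fg^0\cap\Ann_\fl F$ has finite codimension in $\fg^0$ and stabilizes $\fk^\perp\subset(\fg^0)^*$. Together with (1.3), this gives $\fk^\perp\subset\fg^\flat$. So for each $j>0$, all $y$ in a subspace of finite codimension of $\fg^j$ satisfy
$$[x_1,[\dots,[x_s,y]\dots]]\in\fk\quad\mbox{for all $x_1,\dots,x_s$ of negative degrees with sum }-j.$$
Let $E\subset X^*$ be the image of $F^*$. It is killed by $\fk$ and by all elements of negative degree. For $y$ as above and $\vp\in E$ we get $x_1\cdots x_sy\vp=[x_1,[\dots,[x_s,y]\dots]]\vp=0$. As $X$ generates $V$, this means $y\vp=0$. Hence $E\subset V^\flat$.

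A weight vector of $\TT(\fl,F,\alpha)$ is determined by its values on $2^q$ fixed monomials in odd elements. So a finite dimensional space $E'\subset U(\fg^0)E$ separates the points of each weight space of $X$. Since $V$ is irreducible, the sum of the spaces $\fg^{i_1}\cdots\fg^{i_s}E'$, over positive $i_1,\dots,i_s$ with sum $j$, separates the points of each weight space of $V^{-j}$. This sum is finite dimensional because $E'\subset V^\flat$. So $V$ is quasi-finite.\qed

\stat{Remark 3.2}Let $\fg$ be the semidirect product of $\fv$ with an abelian ideal having basis $\{K,I_\nu\,|\,\nu\in M\}$, where $K$ is central and
$$[L_\mu,I_\nu]=(\nu+2\mu)I_{\mu+\nu}+\delta_{\mu,-\nu}f(\mu)K.$$
Then $\C K$ is a direct summand of $\fg^0$. A fiber on which the $I_\nu$ act as $0$ and $K$ acts as $1$ violates (1.3).

\pf[Proof of Theorem 1.2] Let $\fg=\fg(R)$ and let $V$ be a nontrivial Harish-Chandra module. Since $R=[R,R]$, the ideal generated by $\fv$ is $\fg$, so $V\ne V_0$. By Theorem 1.1 we are in the setting (2.3), possibly with $f=0$, and we use its notation. Write $a_{t^\gamma}=a_\gamma$ and extend linearly, so that $[a_p,b_q]=\sum_j(a_{(j)}b)_{\ptl^j(p)q}/j!$.

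{\bf Claim 1.} For $\vp\in V^\natural$, $\gamma\in\G$ and $a\in R$ of degree $\gamma$, we have $a_{pt^\gamma}\vp=0$ for all $p$ in some power of $\fm$.

The elements $a$ having this property for all $\gamma$ of their degree span a graded $\C[T]$-submodule $R'$. Suppose that $[a_{pt^\gamma},b_{qt^\delta}]\vp=0$ for all $p,q$ in a power of $\fm$. Then every $(a_{(j)}b)_{pqt^{\gamma+\delta}}$ kills $\vp$ for $p,q$ in a higher power. This follows by descending induction on $j$: discard the terms of index greater than $j$, replace $(p,q)$ by $(pt^\mu,qt^{-\mu})$, and take the coefficient of $\mu^j$. Applied to $\omega$ and $b$ with $\gamma=0$, this gives $Tb\in R'$. Applied to $Ta$ and $Tb$, it shows that $R'$ contains the coefficients of $\lambda(\lambda+T)[a_\lambda b]$, hence those of $[a_\lambda b]$. So $R'=R$, proving the claim.

Let $\{d_i\}$ be a basis of $\DD'$ and put $t^\gamma=\exp(\gamma y+\sum_id_i(\gamma)x_i)$ for $\gamma\in\ker f$. This identifies the $\fm$-adic completion of $A$ with $\hat A=\C[[y,x_1,x_2,\dots]]$, a power series ring in finitely many variables, with $\ptl=\ptl/\ptl y$ and $d_i=\ptl/\ptl x_i$. By Claim 1, the action of $\fg^0$ on $V^\natural\cap(V^0)^*$ extends by continuity to $\hg={\rm span}\{a_p\,|\,a\in R^f,\ p\in\hat A\}$. Let $J\subset\hat A$ be the ideal generated by the $x_i$, and $\fn$ the ideal of $\hg$ spanned by the $a_p$ with $p\in J$.

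Take $E_0$ as in the proof of Lemma 2.9, and let $\hat\ff$ be its stabilizer in $\hg_\ev+\DD$. This is an open subalgebra, complementary to $\DD$, which contains $p\ptl$ whenever $p(0)=0$. Put $\fq=\hat\ff\cap\hg_\ev$.

{\bf Claim 2.} $\hg_\ev=\C\ptl\oplus\fq$, and $\fn$ kills a nonzero finite dimensional $\fq$-stable subspace $E_1$ of $V^\natural\cap(V^0)^*$.

Let $z\in\fn_\ev$ and write $z\in d+\hat\ff$ with $d\in\DD$. If $d\ne0$, choose a linear function $p\in\hat A$ with $d(p)=1$. By the PBW theorem $z^k-d^k\in U(\hat\ff)H_{\le k-1}$, so
$$(\ad z)^k(p^k\ptl)\equiv k!\,\ptl\pmod{\hat\ff}.$$
The left side has coefficients in $J^k$, so it lies in $\hat\ff$ for large $k$. This contradiction shows that $\fn_\ev\subset\hat\ff$. If now $z\in\hg_\ev$ lies in $d+\hat\ff$, then $[z,x_i\ptl]\in\fn_\ev$ forces $d(x_i)=0$. Hence $\hg_\ev=\C\ptl\oplus\fq$.

Since $[x_i\ptl,a_p]=a_{x_i\ptl(p)}$ and $[x_i\ptl,\ptl]=0$, we get $\fn_\ev=[\fn_\ev,\fq]$. On the finite dimensional module $U(\fq+\fn)E_0$, the image of $\fn_\ev$ is a solvable ideal in that of $\fq$. So $\fn_\ev$ acts by nilpotent operators, and Engel's theorem proves the claim.

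The module $U(\hg)E_1$ is killed by $\fn$, and $\hg/\fn$ is the completed annihilation algebra of $R^f$. So it is a conformal $R^f$-module \cite{CK}, with $a_{(j)}=a_{y^j}$ and $T=\omega_{(0)}=-\ptl$. It is torsion-free, and it is finite by Claim 2 and the PBW theorem. Take a nonzero submodule $\NN'$ of minimal rank. Torsion conformal modules are trivial, so $\NN=\hg\NN'$ lies in every nonzero submodule of $\NN'$. Thus $\NN$ is normalized.

The rule $w_{-\lambda}\mapsto w|_{V_\lambda}$ defines a nonzero $\fg^0$-homomorphism from $\NN[-\lambda_0]$ to the graded dual $X$ of $V^0$, which is irreducible. The graded dual of $V$ is $X$ if $f=0$, and $V_{-f}(X)$ otherwise. Graded duality permutes the Harish-Chandra modules, so all nontrivial ones are on the list.

Conversely, $\NN[\alpha]$ is uniformly bounded. For $V_f(X)$ we argue as in \cite{BZ}. A weight space of level $-j$ is spanned by finitely many families $a^1_{\gamma_1}\cdots a^s_{\gamma_s}w_{\lambda-\sum\gamma_i}$, in which $a^i$, $w$ and $f(\gamma_i)<0$ are fixed. Apply a product of elements of positive degrees with sum $j$. By (1.4) the result is a polynomial in the $\gamma_i$, of degree bounded in terms of $j$. Such products detect nonzero vectors, so each family is itself polynomial and spans a finite dimensional space.

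Finally let $\G=M$. By (1.4),
$$a_{\sigma-\lambda}w_\lambda=w'_\sigma\quad\mbox{for all }\sigma\in\alpha+M,\qquad\mbox{where }w'=\sum_j\frac{(-T-\lambda)^j}{j!}a_{(j)}w.\eqno(3.2)$$
For a proper submodule $S$ of $\NN[\alpha]$, the set $\{w\,|\,w_\sigma\in S\mbox{ for all }\sigma\}$ is a proper conformal submodule, hence zero. By (3.2), $\fg S=0$. So the invariants, which have weight $0$, form the unique maximal submodule. Let $X$ be the quotient. As $\NN$ is free over $\C[T]$, the map $w\mapsto(w_\sigma)_\sigma$ embeds it in $\prod_\sigma X_\sigma$, with $T$ acting as $-\sigma$. By (3.2), the image is the $\C[T]$-span of the sequences $(a_{\sigma-\lambda}v)_\sigma$ for $a\in R$, $\lambda\in\alpha+M$ and $v\in X_\lambda$. The operators $a_{(j)}$ are then recovered from (1.4). So $X$ determines $\NN$ and $\alpha+M$. The weights of $V_f(X)$ determine $f$, and its top level is $X$.\qed

\pf[Proof of Theorem 1.3] (1) Suppose that $\fg$ is not uniformly bounded, and apply Lemma 3.1 to the $\fv$-module $\fg$. The module $\bigoplus_kS_{\lambda-ku}$ in its proof has a nontrivial irreducible highest weight subquotient over a rank one Virasoro algebra. By the character formulas of \cite{FF}, its multiplicities are not polynomially bounded. This proves the first assertion.

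Now let $V$ be a uniformly bounded Harish-Chandra module, and suppose that the $\fv$-module $\fg/\Ann V$ is not uniformly bounded. Apply Lemma 3.1 to it, with $\rho$ so large that every ball of radius $\rho$ contains a box for $V$. We get a nonzero operator $x$ on $V$, of weight $\gamma\ne0$, commuting with all $L_\mu$ in the range (3.1). Let $|\mu-2ku|\le\rho$. By (2.1), for a box within $\rho$ of $ku$, the operator $x$ commutes with $L_\mu L_0$ as well as with $L_\mu$. Hence $L_\mu x=xL_\mu=0$. By Lemma 2.3(1), $x$ kills every $V_\lambda$ with $\lambda\ne0$ and has image in $V_0$. As $\gamma\ne0$, this forces $x=0$, a contradiction.

(2) Grade $\fv$ by a surjection $f:M\to\Z$. Form the local Lie algebra
$$(\fv^{-1}\oplus\fv^{-1})\oplus\fv^0\oplus(\fv^1\oplus\fv^1),$$
in which the first copies bracket as in $\fv$, so do the second copies, and different copies of opposite degrees commute. Let $\fg$ be the minimal graded Lie algebra with this local part \cite{Ka}. It is generated by the local part, and for $k>0$ no nonzero element of $\fg^{\pm k}$ commutes with $\fg^{\mp1}$. The subalgebra generated by the first copies has the same property, since its part of degree $\pm k$ commutes with the second copy of $\fv^{\mp1}$. It is therefore the minimal algebra with the local part of $\fv$. This is $\fv$, which is simple and, as $n\ge2$, generated by its local part. A nonzero ideal of $\fg$ meets the simple algebra $\fv^0$, so it contains $L_0$ and equals $\fg$.

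Let $f(\gamma)=k>0$. An element of $\fg_\gamma$ is determined by its successive brackets with $k$ elements $L_{\nu_1},\dots,L_{\nu_k}$ of degree $-1$, each taken from either copy. By the Jacobi identity, the result is $L_{\gamma+\sum\nu_i}$ times a polynomial of degree $<2k$ in the complex numbers $\nu_i$. Hence $\dim\fg_\gamma\le2^k\binom{3k-1}{k}\le16^k$, and likewise in negative degrees.

So the adjoint module is a Harish-Chandra module. Its set of weights is all of $M$, so it is not of the form $V_{f'}(X)$. The second copy of $\fv^{-1}$ commutes with all $L_\mu$ with $f(\mu)>0$, so by Lemma 2.3(1) the module is not uniformly bounded.\qed

\end{document}
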